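\documentclass[12pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\MV}{\operatorname{MV}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\poly}{L^{O(1)}}
\newcommand{\pair}[1]{\langle #1\rangle}
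\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Numerical Root Finding in Softly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a square system of Laurent polynomial equations in a fixed number of variables can be solved numerically with a number of bit operations that is linear, up to polylogarithmic factors, in the number of lattice points of its Newton polytopes plus their mixed volume. A deterministic algorithm finds all well-conditioned roots of any system with floating point coefficients. Combined with a random perturbation, it is a coefficientwise backward stable solver for every input, including systems with multiple solutions or solutions on the boundary of the toric compactification. The main tool is an exchange theorem for polynomial maps, which we derive from a residue identity.
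\end{abstract}

{\small \textbf{AMS subject classifications ---} 65H10, 14M25, 68W30, 32U40}

\section{Introduction}
Let $f_1,\dots,f_n$ be Laurent polynomials in $n$ variables with Newton polytopes $P_1,\dots,P_n$. Two numbers measure the problem of solving $f_1=\cdots=f_n=0$:
\[
N=\sum_{i=1}^n|P_i\cap\Z^n|,\qquad \delta=\MV(P_1,\dots,P_n).
\]
The first is the number of coefficients of a general system with these polytopes, and the second is its number of solutions \cite{Ber75}. Telen \cite{Tel20} considers systems of high degree in few variables. His goal is to find \emph{all} solutions with small backward error, even when some of them lie on or near the boundary of the toric variety $X$ of $P_1+\cdots+P_n$. His method works in the Cox ring of $X$. It uses a resultant matrix with at least as many rows as $P_1+\cdots+P_n$ has lattice points, followed by an eigenvalue problem of size $\delta$, and its accuracy is supported by experiments.

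In this paper we prove that this goal can be reached on every input, at the cost of reading $N$ coefficients and writing $\delta$ points, up to polylogarithmic factors.

\subsection*{Applications}
The number of variables is fixed throughout, as is natural for intersecting plane curves or locating the critical points of a polynomial approximant. The polytopes are arbitrary. They may differ from each other, be very thin, or have lower dimension. The coefficients may differ by many orders of magnitude, and errors are measured relative to each coefficient. For unmixed systems the cost is polylogarithmic per solution.

\subsection*{Related work}
For $n=1$, nearly optimal root finding goes back to Pan \cite{Pan02}. Moroz \cite{Mor21} obtained a softly linear bound for well-conditioned polynomials by piecewise approximation, and suggested that his approach should help with systems. The work closest to ours is that of Imbach and Moroz \cite{IM23}. They find all roots of bounded relative condition number of a univariate floating point polynomial in softly linear time. Our Theorem \ref{thm:det} is the analogue for all $n$, with a worse dependence on the precision.

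For $n\ge2$, Bender and Telen \cite{BT22} proved the regularity statement needed in \cite{Tel20} and extended the method to multiple solutions. Their method still forms $\delta\times\delta$ multiplication matrices. Polyhedral homotopies \cite{HS95,DTWY} follow $\delta$ paths and evaluate the system at every step of each. Malajovich \cite{Mal20,Mal25} bounds the number of steps in terms of a condition length. Symbolic methods for sparse systems are analysed in \cite{JMSW09}. For dense systems of degree $d$ over $\mathbb Q$, exact parametrizations can be computed in time close to their size \cite{MS16,HL21}, but that size is generically about $d^{2n-1}$ bits, while $\delta=d^n$. Subdivision with local approximation is used in practice \cite{NNT15}, and fast multivariate evaluation with absolute error is studied in \cite{GHHKS}. We have found no bound over $\C$ in the literature that is softly linear in $N+\delta$ for any $n\geq 2$.

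Several of our tools have known origins. The balls of Section \ref{sec:norms} are Macbeath regions, and our hierarchy of them is inspired by \cite{BL88,AFM17}. The Fourier tables follow \cite{Mor21,IM23}. The smoothing in Lemma \ref{lem:smooth} is the logarithmic Laplace transform used in \cite{Gro90}. Root counts are expressed through K\"ahler forms in \cite{MR04}. The proof of Theorem \ref{thm:exchange} combines a Stokes identity from residue theory \cite{GH78} with an estimate in the style of \cite{CLN69}. Random perturbation is used to obtain backward stability for eigenvalue problems in \cite{BGKS}.

\subsection*{Contributions}
The following is a short form of Theorems \ref{thm:det} and \ref{thm:stable}.

\begin{theorem}
Fix $n$. Suppose that each exponent and each floating point coefficient of $f_1,\dots,f_n$ is given with $O(L)$ bits. Each of the following tasks takes $(N+\delta)\poly$ bit operations.
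\begin{enumerate}
\item Deterministically, compute to $L$ bits all roots in $(\C^*)^n$ whose relative condition number is at most $2^L$.
\item With probability at least $1-2^{-L}$, compute to $L$ bits $\delta$ distinct roots of one system whose coefficients differ from the given ones by a relative error of at most $2^{-L}$.
\end{enumerate}
\end{theorem}

The algorithm covers the roots by balls on which each equation is close to a polynomial of degree $O(L)$. Covering the whole torus would be too expensive: the number of balls would be governed by the volume of $P_1+\cdots+P_n$, which can be far larger than $N+\delta$. We therefore descend from large balls to small ones, with a separate scale for each equation. On a large ball, an equation is replaced by a linear form that only reflects the sizes of its terms.

A ball is kept if it carries enough mixed Monge--Amp\`ere mass. The total mass is about $\delta$, so few balls are kept. The difficulty is to show that no root is lost, and this is what the exchange theorem does.

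\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects standard tools and Section \ref{sec:setup} describes the input. In Section \ref{sec:norms} we attach norms to a polynomial and use them to evaluate it quickly. Section \ref{sec:exchange} contains the exchange theorem and its consequence for roots. The algorithm and the main theorems are in Section \ref{sec:alg}, and Section \ref{sec:examples} gives examples.

\section{Preliminaries}\label{sec:prelim}
The letters $c,C$ denote small and large positive constants. These, and the constants implied by $O$, $\lesssim$ and $\approx$, depend only on $n$. We may assume that $L$ is large in terms of $n$. Bit operations are counted on a random access machine.

We write $|v|$ for the maximum norm, $\DD^n$ for the closed unit polydisc, and $\ex(z)=\exp(2\pi z)$. Through $t=\ex(z)$ we identify $(\C^*)^n$ with $\T=\C^n/\ii\Z^n$.

\subsection{Computational tools}
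Our norms have the form $\|v\|=\max_j|\lambda_j(v)|$ with real linear forms $\lambda_j$, and are used on both $\R^n$ and $\C^n$. A \emph{frame} for such a norm is a list of $n$ real linear forms with
\[
c_0\|v\|\le\max_s|\ell_s(v)|\le\|v\| .
\]
This inequality extends from $\R^n$ to $\C^n$, since $\|v\|=\max_\vartheta\|\Re(e^{\ii\vartheta}v)\|$. Choosing $n$ of the $\lambda_j$ with the largest determinant gives a frame with $c_0=1/n$. We fix a smaller $c_0=c_0(n)$, so that a frame can also be computed when the norm is only known up to the constant factor in Proposition \ref{prop:data}.

For a finite set $Q$, let $w_v(Q)=\max_{a,b\in Q}|\pair{a-b,v}|$. A \emph{greedy simplex} of $Q$ is obtained from any point of $Q$ by repeatedly adding a point farthest from the current affine span. The points of $Q$ have bounded barycentric coordinates with respect to it, so its widths $w_v$ are $\approx w_v(Q)$.

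We use the following facts.
\begin{enumerate}
\item[(F1)] Given a rational frame, one computes in polynomial time a \emph{reduced basis} $e_1,\dots,e_n$ of $\Z^n$, satisfying $\|\sum y_se_s\|\approx\sum|y_s|\|e_s\|$ for real $y_s$ \cite{LLL82}. A ball of radius $\rho$ about $0$ contains $\approx\prod_s(1+\rho/\|e_s\|)$ lattice points.
\item[(F2)] Consider a first-order formula over $\R$ with $O(1)$ variables and $O(1)$ rational polynomials of degree $O(m)$. It can be decided in time polynomial in $m$ and the bit size. If it defines a finite set, the points can be approximated in time polynomial in these and the precision. The boundary of the set it defines lies in a hypersurface of degree $m^{O(1)}$ \cite[Chapters 13--14]{BPR06}.
\item[(F3)] In a ball of bounded radius, the $\sigma$-neighbourhood of a real hypersurface of degree $D$ has volume at most $\sigma D^{O(1)}$ for $\sigma\le1$ \cite{Won93}. Hence a set as in (F2) that lies in such a ball and has volume at least $\mu$ contains a ball of radius $\mu m^{-O(1)}$.
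\item[(F4)] For a holomorphic map $\Phi$ to $\C^n$ and a measurable set $\Omega\subset\C^n$, we have $\vol\Phi(\Omega)\le\int_\Omega|\det d\Phi|^2$. If $\Phi$ is polynomial of degree at most $m$, each value has at most $m^n$ nondegenerate preimages, so the integral is at most $m^n\vol\Phi(\Omega)$.
\item[(F5)] Let $\Lambda\geq2$ and let $G$ be holomorphic on $\{|v|<1/\Lambda\}$, with $|G|\le\Lambda$, $G(0)=0$ and $|\det dG(0)|\ge1/\Lambda$. Then $G$ has no other zero with $|v|\le\Lambda^{-C}$. If $\tilde G$ is holomorphic and $\epsilon=\sup|\tilde G-G|\le\Lambda^{-2C}$, then $\tilde G$ has a zero $v$ with $|v|\le\Lambda^C\epsilon$ and $|\det d\tilde G(v)|\ge\frac12|\det dG(0)|$. This is the inverse function theorem with Cauchy's estimates.
\end{enumerate}

We need to recognize nearly equal balls without comparing all pairs.

\begin{lemma}\label{lem:key}
There is a function $\key(W,z)$ of an invertible rational matrix $W$ and a rational point $z\in\T$, computable in polynomial time, with the following properties.
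\begin{enumerate}
\item If $\key(W,z)=\key(W',z')$, then $z'=z+v$ for some $v\in\C^n$ with $|Wv|\lesssim1$.
\item Given $(W,z)$, the pairs $(W',z+v)$ with $|W'\cdot|\approx|W\cdot|$ and $|Wv|\lesssim1$ have $O(1)$ keys.
\end{enumerate}
The same holds for real points $z\in\R^n$.
\end{lemma}
\begin{proof}
By Cholesky factorization, replace $W$ by a rational upper triangular matrix that gives a comparable norm and has powers of two on the diagonal. Subtract from row $i$ multiples in $[0,1)$ of the rows $j=i+1,\dots,n$, in this order, to achieve $W_{ij}\in W_{jj}\Z$. The norm changes by a bounded factor.

Two matrices normalized in this way and giving comparable norms satisfy $W'=UW$, where $U$ is triangular and $U^{\pm1}$ are bounded. Each $U_{jj}$ is a power of two. Once $U_{ii},\dots,U_{i,j-1}$ are known, the condition $W'_{ij}\in W'_{jj}\Z$ confines $U_{ij}$ to a coset of $U_{jj}\Z$. So there are $O(1)$ possibilities for $W'$.

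Let $(e_s)$ be a reduced basis for $|W\cdot|$, put $n_s=\lceil|We_s|\rceil$, and write $\Im z=\sum\theta_se_s$. The key consists of $W$, the vector $\lfloor W\Re z\rfloor$ and the residues $\lfloor n_s\theta_s\rfloor \bmod n_s$. Both properties now follow from (F1).
\end{proof}

\subsection{Mixed Monge--Amp\`ere mass}
Let $h_Q$ be the support function of a polytope $Q$. The next lemma is well known; compare \cite{Ras03}.

\begin{lemma}\label{lem:mass}
Let $Q_1,\dots,Q_n$ be full-dimensional rational polytopes. Let $U_i$ be smooth plurisubharmonic functions on $\T$ such that $U_i(z)-h_{Q_i}(\Re z)$ is bounded above. Then
\[
\int_\T dd^cU_1\wedge\cdots\wedge dd^cU_n\lesssim\MV(Q_1,\dots,Q_n).
\]
\end{lemma}
\begin{proof}
After scaling, the $Q_i$ are lattice polytopes. Put $V_i=\frac1{4\pi}\log\sum_{b\in Q_i\cap\Z^n}|t^b|^2$. For each $R$, the function $\max(U_i,V_i-R)$ defines a bounded semipositive metric on the line bundle of $Q_i$ over a smooth toric compactification. The mixed Monge--Amp\`ere measure of these metrics \cite{BT82} has total mass a fixed multiple of the intersection number, which is the mixed volume \cite{Ful93}. On any compact subset of $\T$ the maximum equals $U_i$ when $R$ is large.
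\end{proof}

\section{Problem setup}\label{sec:setup}
The input is $f=(f_1,\dots,f_n)$, where $f_i=\sum_{a\in A_i}c_{i,a}t^a$, all $c_{i,a}\neq0$, and $P_i=\Conv(A_i)$. We say that $f$ has \emph{size} at most $L$ if $|a|\le2^L$ for all exponents and each coefficient is given as $(p+\ii q)2^s$, with integers $|p|,|q|,|s|\le2^L$. Then $N,\delta\le2^{O(L)}$.

Put $\|f_i\|_t=\sum_a|c_{i,a}t^a|$. The \emph{relative condition number} of a root $t=\ex(\zeta)$ is
\[
\kappa(f,\zeta)=\|\mathcal J^{-1}\|,\qquad \mathcal J_{ij}=\frac{t_j\,\partial f_i/\partial t_j}{\|f_i\|_t},
\]
with the operator norm induced by $|\cdot|$. It measures the relative change in the coordinates of the root under relative changes in the coefficients. We call $\zeta$ \emph{well-conditioned} if $\kappa(f,\zeta)\le2^L$. To compute $\zeta$ \emph{to $L$ bits} means to give a point of $\T$ within distance $2^{-L}$ of it. This determines each $t_j$ with relative error $O(2^{-L})$.

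Fix integers $h_{i,a}$ with $|c_{i,a}|\approx\ex(h_{i,a})$. For $x\in\R^n$, define the tropical polynomial and the \emph{gaps}
\[
\varphi_i(x)=\max_{a\in A_i}\big(h_{i,a}+\pair{a,x}\big),\qquad g_{i,a}(x)=\varphi_i(x)-h_{i,a}-\pair{a,x}\ge0 .
\]

\begin{lemma}\label{lem:root}
Let $\zeta$ be well-conditioned and $x=\Re\zeta$. There are $a_i,b_i\in A_i$, with gaps $O(L)$ at $x$, such that the vectors $a_i-b_i$ are linearly independent. Moreover $|x|\le2^{O(L)}$.
\end{lemma}
\begin{proof}
Choose $b_i$ of gap $0$. Since $f_i(t)=0$, row $i$ of $\mathcal J$ equals $\sum_a(a-b_i)c_{i,a}t^a/\|f_i\|_t$. We have $|\det\mathcal J|\ge2^{-O(L)}$. Expanding by multilinearity gives $a_1,\dots,a_n$ with $\det(a_i-b_i)\ne0$ and $\prod_i\ex(-g_{i,a_i}(x))\ge2^{-O(L)}$. Then $|\pair{a_i-b_i,x}|\le2^{O(L)}$, and Cramer's rule bounds $x$.
\end{proof}

\section{Tropical norms and fast evaluation}\label{sec:norms}
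In this section $f$ is a single polynomial, and we drop the index $i$. Let $T\ge1$ be a power of two. Define a seminorm and a set of exponents by
\[
|v|_{x,T}=\max_{a,b\in A}\frac{|\pair{a-b,v}|}{T+g_a(x)+g_b(x)},\qquad Q_T(x)=\{a\in A: g_a(x)\le T\}.
\]
On the unit ball of this seminorm, $\varphi$ differs from an affine function by $O(T)$.

\begin{lemma}\label{lem:norm}
\begin{enumerate}
\item $|v|_{x,2T}\le|v|_{x,T}\le2|v|_{x,2T}$.
\item If $r=|y-x|_{x,T}\le1$, then $|g_a(y)-g_a(x)|\le r(T+g_a(x))$. If $r\le1/4$, the seminorms $|\cdot|_{x,T}$ and $|\cdot|_{y,T}$ agree within a factor $2$, and $Q_T(y)\subset Q_{2T}(x)\subset Q_{3T}(y)$.
\item $|v|_{x,T}\approx\max_{T'\ge T}w_v(Q_{T'}(x))/T'$, where $T'$ runs over the powers of two.
\end{enumerate}
\end{lemma}
\begin{proof}
The first statement is clear. For the second, write $g_a(y)=\max_b\big(g_a(x)-g_b(x)+\pair{b-a,y-x}\big)$. Each term is at most $g_a(x)+r(T+g_a(x))$. A term with $g_b(x)=0$ is at least $g_a(x)-r(T+g_a(x))$. The remaining claims follow from this inequality. For the third statement, assign to a pair $a,b$ the least $T'\geq T$ with $a,b\in Q_{T'}(x)$.
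\end{proof}

\begin{lemma}\label{lem:smooth}
There is a smooth convex function $u_T$ on $\R^n$ with $\nabla u_T\in P$ and $\nabla^2u_T(x)[v,v]\gtrsim T|v|_{x,T}^2$ for all $x,v\in\R^n$.
\end{lemma}
\begin{proof}
Let $\hat h$ be the least concave function on $P$ with $\hat h(a)\ge h_a$. Using Lebesgue measure on the affine span of $P$, put
\[
u_T(x)=T\log\int_P e^{(\hat h(p)+\pair{p,x})/T}\,dp .
\]
Consider the probability density on $P$ proportional to $e^{-g/T}$, where $g(p)=\varphi(x)-\hat h(p)-\pair{p,x}$. The gradient of $u_T$ is its mean, and the Hessian is $1/T$ times its covariance.

The function $g$ is convex and nonnegative, and it vanishes at an exponent $b$ of gap $0$. Let $S=\{g\le T\}$. For $s\ge1$ we have $\{g\le sT\}\subset b+s(S-b)$, so $\int e^{-g/T}\lesssim\vol S$. The density therefore dominates a constant multiple of the uniform probability density on $S$. Hence the variance of $\pair{p,v}$ is $\gtrsim w_v(S)^2$. Finally, $S$ contains $b+(a-b)T/(T+g_a(x))$ for every $a\in A$, so $w_v(S)\ge\frac12T|v|_{x,T}$.
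\end{proof}

\begin{proposition}\label{prop:data}
Fix a constant $C_*$. After $|P\cap\Z^n|\poly$ bit operations of preprocessing, the following can be computed in time $\poly$ for any rational $z=x+\ii\theta$ of bit size $\poly$ with $|x|\le2^{C_*L}$:
\begin{enumerate}
\item an exponent $a_0$ with $g_{a_0}(x)\le1$;
\item for any $T\le2^{C_*L}$, a list of $O(L)$ linear forms of bit size $O(L)$ whose maximum modulus is $\approx|\cdot|_{x,T}$, with constants independent of $C_*$;
\item the value $f(\ex z)\ex(-h_{a_0}-\pair{a_0,z})$, with absolute error $2^{-C_*L}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: splitting the support.} We partition $A$ into $O(1)$ pieces, each having a convex hull of volume $\lesssim|P\cap\Z^n|$. Volumes are taken relative to the lattice in the affine span of the piece.

Take a greedy simplex $\Delta$ of $A$, and a reduced basis of that lattice for the norm with unit ball $\Delta-\Delta$. If all basis vectors have norm at most a small constant, then $\Delta$ contains $\gtrsim\vol\Delta\approx\vol P$ lattice points, and we stop. Otherwise, by (F1), the coordinate along some basis vector takes $O(1)$ values on $A$. We split $A$ accordingly and continue in lower dimension.

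It suffices to treat the pieces separately. For each piece and each $T'$, Step 2 finds the greedy simplex of a list lying between the sets $Q_{T'}(x)$ and $Q_{3T'}(x)$ of that piece. It also finds an exponent of gap at most $1/4$ in that piece. Of these exponents, the one maximizing $h_a+\pair{a,x}$ answers query 1.

For query 2, at each $T'$ keep the pieces whose exponent is within $T'+1$ of that maximum. The union of their lists lies between the sets $Q_{T'}(x)$ and $Q_{6T'}(x)$ of $f$, and its widths are comparable to those of the union of their simplices. So Lemma \ref{lem:norm}(3) provides the forms. For query 3 we add the values of the pieces.

After a monomial change of variables we may thus assume that $P\subset\R^d$ is full-dimensional, and we must do the preprocessing in time $\vol(P)\poly$.

\emph{Step 2: a hierarchy of nets.} Choose $T_*=2^{K_*}$ with $K_*=O(L)$, and $r=c/K_*$, such that $Q_{T_*}(0)=A$ and every query point has $|x|_{0,T_*}\le r$. We build finite sets $Y_T\subset\R^d$ for $T=T_*,T_*/2,\dots,1$, starting with $Y_{T_*}=\{0\}$. Each $y\in Y_T$ stores its list $Q_{2T}(y)$, a greedy simplex of this list, and a frame $W$ for $|\cdot|_{y,T}$.

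For $y\in Y_{2T}$, take a grid of $O(1)$ \emph{candidates} $y'$ that covers the ball $|y'-y|_{y,2T}\le r$ with mesh $\epsilon r$. Here $\epsilon$ is a small constant. Call $y$ the parent of these candidates.

By Lemma \ref{lem:norm}(1,2) and the choice of $r$, a candidate is within $1/4$ of each of its ancestors, in the norm of that ancestor. Indeed, there are at most $K_*$ steps, and by induction each has length $O(r)$ in that norm. So the list of $y'$ is found by scanning the list of its parent. A frame $W$ for $y'$ is found from its own simplex and those of its ancestors, by Lemma \ref{lem:norm}(2,3). We put in $Y_T$ one candidate for each value of $\key(W/(\epsilon r),y')$, and store a pointer from every candidate to its representative.

Given a query $x$ and $y\in Y_{2T}$ with $|x-y|_{y,2T}\le r$, choose a nearest candidate and follow its pointer. For small $\epsilon$, Lemma \ref{lem:key}(1) shows that we arrive at $y''\in Y_T$ with $|x-y''|_{y'',T}\le r$. Its list lies between $Q_T(x)$ and $Q_{3T}(x)$. At $T=1$, an exponent of gap $0$ at $y''$ has gap at most $1/4$ at $x$. This is what Step 1 requires.

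\emph{Step 3: the size of the hierarchy.} Let $|\cdot|^*_{y,T}$ be the dual norm, and let $M_T(y)$ be the number of $q\in\Z^d$ with $|q|^*_{y,T}\le CT$. The list of $y$ has at most $M_T(y)$ elements. We claim that, for any constant $C$,
\begin{equation}\label{eq:netsize}
\sum_{y\in Y_T}M_T(y)\le\vol(P)\poly .
\end{equation}

Choose $d$ pairs of exponents, with differences $q_s=a_s-b_s$ and denominators $\tau_s=T+g_{a_s}(y)+g_{b_s}(y)$, that maximize $|\det(q_s/\tau_s)|$. Put $D=|\det(q_s)|\geq1$. The forms $q_s/\tau_s$ are a frame, and $\tau_s\ge T$. So the points counted by $M_T(y)$ lie in a bounded multiple of the lattice parallelepiped $\sum_s[-1,1]q_s$. Hence $M_T(y)\lesssim D$.

Let $U$ be the sum of the $u_{T'}$ over $1\le T'\le16T_*$. The ball $|x-y|_{y,T}\le1/4$ has volume $\approx\prod\tau_s/D$. On this ball, Lemmas \ref{lem:norm} and \ref{lem:smooth}, applied with $T'\approx\tau_s$, give $\nabla^2U[v,v]\gtrsim\sum_s\pair{q_s,v}^2/\tau_s$. So $\det\nabla^2U\gtrsim D^2/\prod\tau_s$ there, and its integral over the ball is $\gtrsim D$.

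By Lemmas \ref{lem:norm}(2) and \ref{lem:key}(2), a point lies in $O(r^{-d})$ of these balls. Also $\int_{\R^d}\det\nabla^2U\lesssim K_*^d\vol P$, because $\nabla U$ is injective with values in $(K_*+5)P$. This proves \eqref{eq:netsize}, and bounds the cost of Step 2.

\emph{Step 4: Fourier tables.} Take $T\approx L$ so large that terms of gap more than $T$ can be ignored in query 3. Fix $y\in Y_T$, an exponent $b$ of gap $0$ at $y$, and a reduced basis $(e_s)$ for $|\cdot|^*_{y,T}$. Each exponent in the list of $y$ is $b+\sum j_se_s$ with $|j_s|\le n_s=\lfloor CT/|e_s|^*_{y,T}\rfloor$. By (F1), $\prod(2n_s+1)\lesssim M_T(y)$. Choose powers of two $\nu_s\approx2n_s+1$ with $\nu_s>2n_s$.

For a query with $|x-y|_{y,T}\le r$, write $\pair{e_s,z-y}=\ii p_s/\nu_s+\omega_s$, with $p_s\in\Z$ and $|\Im\omega_s|\le1/\nu_s$. Then $n_s|\omega_s|\lesssim T$. Up to a monomial factor of modulus $O(1)$, the required value is
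\[
\sum_j\tilde c_j\,\ex\Big(\ii\sum_s j_sp_s/\nu_s\Big)\,\ex\Big(\sum_sj_s\omega_s\Big).
\]
Here $\tilde c_j=c_a\ex(\pair{a,y}-\varphi(y))=O(1)$ for $a=b+\sum j_se_s$ in the list, and $\tilde c_j=0$ otherwise.

The argument of the last factor is $O(T)$. We may therefore replace that factor by its Taylor polynomial of order $O(T)$ in the variables $n_s\omega_s$ with $n_s>0$. Each Taylor coefficient of the sum, as a function of $p$, is a discrete Fourier transform of size $\prod\nu_s$. We tabulate these $\poly$ transforms to $O(L)$ bits by FFT. By \eqref{eq:netsize}, the total cost is $\vol(P)\poly$.
\end{proof}

\section{An exchange theorem}\label{sec:exchange}
The next theorem says that near a solution of a square system, some nonempty set of equations can be exchanged for linear ones that have a large set of possible right-hand sides. The linear form replacing the $j$-th equation must come from a list attached to that equation.

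\begin{theorem}[Exchange theorem]\label{thm:exchange}
Let $\lambda_{i,s}$, $1\le i,s\le n$, be linear forms such that $B=\{v\in\C^n:|\lambda_{i,s}(v)|<1\text{ for all }i,s\}$ is bounded. Let $\Phi:\C^n\to\C^n$ be polynomial of degree at most $m$, with $|\Phi|\le2^m$ on $B$. There is a set $E\subset\DD^n$ of volume at most $2^{-m}$ with the following property. For each $w\in\DD^n\cap\Phi(\frac12B)$ outside $E$, there are a nonempty $J\subset\{1,\dots,n\}$ and indices $s_j$, $j\in J$, such that
\[
\vol_{2|J|}\big\{(\lambda_{j,s_j}(v))_{j\in J}\ :\ v\in B,\ \Phi_i(v)=w_i\text{ for all }i\notin J\big\}\gtrsim m^{-3n}.
\]
\end{theorem}
\begin{proof}
Fix a smooth function $\chi:\C\to[0,1]$ that is supported in $|y|<1$ and equals $1$ on $|y|\le1/2$. Put $\chi_i=\prod_s\chi(\lambda_{i,s})$. Let $\beta$ be a smooth radial probability density on $\C$, supported in a small annulus about $0$, and let $M(y)$ be its mass in the disc of radius $|y|$. The form $\alpha=M(y)\,dy/(2\pi\ii y)$ is smooth, and $\bar\partial\alpha$ is $\beta$ times the area form. Let $\alpha_i$ be the pullback of $\alpha$ by $\Phi_i-w_i$.

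The $(n,n-1)$-form $\chi_1\alpha_1\wedge\bigwedge_{i\ge2}\bar\partial(\chi_i\alpha_i)$ has compact support. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int\bigwedge_{i=1}^n\big(\chi_i\,\bar\partial\alpha_i+\bar\partial\chi_i\wedge\alpha_i\big)=0 .
\end{equation}
Expand this product, and let $J$ be the set of factors in which the second summand is chosen. The term $J=\emptyset$ is at least $\int_{\Phi(B/2)}\prod_i\beta(y_i-w_i)\,dy$.

For $J\ne\emptyset$ and $s=(s_j)_{j\in J}$, let $\Psi$ be the map obtained from $\Phi$ by replacing $\Phi_j$ with $\lambda_{j,s_j}$ for $j\in J$. Define
\[
G_{J,s}(y)=\sum_{v\in B,\ \Phi(v)=y,\ \det d\Phi(v)\ne0}\left|\frac{\det d\Psi(v)}{\det d\Phi(v)}\right| .
\]
This function vanishes for $|y|>2^m$. By Cauchy--Schwarz and (F4),
\[
\int G_{J,s}=\int_B|\det d\Phi||\det d\Psi|\le2^{O(m)}.
\]
Now $\bar\partial\chi_j$ is a combination of the $d\bar\lambda_{j,s}$ with bounded coefficients. Changing variables to $y=\Phi(v)$, the modulus of the term $J$ in \eqref{eq:stokes} is therefore
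\[
\lesssim\sum_s\int G_{J,s}(y)\prod_{i\notin J}\beta(y_i-w_i)\prod_{j\in J}\frac1{|y_j-w_j|}\,dy .
\]
Let $\beta$ tend to the point mass at $0$. As functions of $w$, these bounds converge in $L^1_{\rm loc}$. For almost every $w\in\Phi(\frac12B)$ we obtain
\begin{equation}\label{eq:residue}
1\lesssim\sum_{J\ne\emptyset}\sum_s\int_{\C^J}G_{J,s}(y_J,w_{J^c})\prod_{j\in J}\frac1{|y_j-w_j|}\,dy_J .
\end{equation}

Consider the part of the right-hand side where $|y_j-w_j|<\epsilon$ for some $j\in J$. Its integral over $w\in\DD^n$ is at most $\epsilon2^{O(m)}$. Take $\epsilon=2^{-Cm}$. By Markov's inequality, outside a set $E$ of volume at most $2^{-m}$ this part is less than half of the lower bound in \eqref{eq:residue}. For $w\notin E$, the remaining part is then $\gtrsim1$ for some $(J,s)$.

The integral of $|y_j-w_j|^{-2}$ over $\epsilon\le|y_j-w_j|\le2^m+1$ is $O(m)$. So Cauchy--Schwarz gives
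\[
m^{-n}\lesssim\int G_{J,s}(y_J,w_{J^c})^2\,dy_J\le m^n\int\sum_v\left|\frac{\det d\Psi(v)}{\det d\Phi(v)}\right|^2dy_J ,
\]
since the sum has at most $m^n$ terms. On the manifold $\{v\in B:\Phi_{J^c}(v)=w_{J^c},\ \det d\Phi(v)\ne0\}$, the functions $\Phi_J$ are local coordinates. The quotient of determinants is the Jacobian of $(\lambda_{j,s_j})_{j\in J}$ in these coordinates. The last integral is thus the volume of the image of this manifold, counted with multiplicity. By B\'ezout's theorem for $\Psi$, the multiplicity is at most $m^n$.
\end{proof}

We now return to the system $f$. We use the parameters
\[
\gamma=2^{-C_1L},\qquad\eta=2^{-C_2L},\qquad K=C_3L,\qquad m=C_4L,\qquad\rho_0=c_0^2/32,
\]
where each integer $C_j$ is large in terms of $n$ and the preceding ones. We choose $C_1$ so that $|\Re\zeta|\le1/(2\gamma)$ for every well-conditioned root (Lemma \ref{lem:root}), and so that
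\begin{equation}\label{eq:fat}
\MV\big(P_1+[-\gamma,\gamma]^n,\dots,P_n+[-\gamma,\gamma]^n\big)\le\delta+1 .
\end{equation}

Let $|\cdot|_{i,x,T}$ be the seminorm of $f_i$. For a \emph{level} $l\in\{0,\dots,K\}$, a vector of levels $k$, and $z\in\C^n$ with real part $x$, put
\[
\|v\|_{i,z,l}=\max\big(|v|_{i,x,2^l},\ \gamma2^{-l}|v|\big),\qquad\|v\|_{z,k}=\max_i\|v\|_{i,z,k_i}.
\]
Let $B_k(z,\rho)=\{v\in\C^n:\|v\|_{z,k}\le\rho\}$. These are norms. They decrease by a factor between $1$ and $2$ when a level goes up by one. They change by a factor at most $2$ when $z$ moves by $1/4$ in the norm. Also
\begin{equation}\label{eq:euclid}
\gamma2^{-l}|v|\le\|v\|_{i,z,l}\le2^{L+C}2^{-l}|v| .
\end{equation}

Choose frames $(\ell_{i,l,s})_s$ for the norms $\|\cdot\|_{i,z,l}$. Choose exponents $a_i\in A_i$ of gap at most $1$ at $x$, and put
\[
F_{i,z}(v)=f_i(\ex(z+v))\ex(-h_{i,a_i}-\pair{a_i,z+v}).
\]
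If $\|v\|_{i,z,0}\le1$, then $|\pair{a-a_i,v}|\le2+g_{i,a}(x)$. So every term of $F_{i,z}(v)$ is $O(1)$, and $|F_{i,z}(v)|\le2^{O(L)}$.

\begin{definition}
A \emph{chart} at $(z,k)$ is a map $\Phi=(\Phi_1,\dots,\Phi_n)$ in which each $\Phi_i$ is one of the forms $\ell_{i,k_i,s}$ or, if $k_i=0$, possibly the function $F_{i,z}/\eta$. The \emph{weight} is
\[
\mathcal W_k(z,\rho,H)=\max_\Phi\int_{B_k(z,\rho)\cap\{|\Phi|\le H\}}|\det d\Phi|^2 ,
\]
where the maximum is over the $O(1)$ charts.
\end{definition}

In a chart, replace each $F_{i,z}/\eta$ by its Taylor polynomial of degree $m$, or by a sufficiently close rational approximation of it, and call the result $\tilde\Phi$. The function $F_{i,z}/\eta$ is bounded by $2^{m/(8n)}$ on the polydisc $\max_s|\ell_{i,0,s}|\le c_0$. Cauchy's estimates give
\begin{equation}\label{eq:approx}
|\Phi-\tilde\Phi|\le2^{-m}\ \text{ on }B_k(z,c_0/4),\qquad
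\left|\int_\Omega|\det d\Phi|^2-\int_\Omega|\det d\tilde\Phi|^2\right|\le2^{-m/2}
\end{equation}
for every measurable $\Omega\subset B_k(z,c_0/8)$. For the second bound, use linear coordinates in which the ball is comparable to the unit ball; the integrals do not depend on the coordinates.

\begin{lemma}\label{lem:transfer}
There is a constant $H$ such that, if $\|z-\zeta\|_{\zeta,k}\le\rho_0$, then $\mathcal W_k(z,4\rho_0,H)\gtrsim\mathcal W_k(\zeta,\rho_0,2)$. This holds for all choices of frames and exponents at the two points.
\end{lemma}
\begin{proof}
We have $\zeta+B_k(\zeta,\rho_0)\subset z+B_k(z,4\rho_0)$. Each frame form at $\zeta$ is a bounded combination of the frame forms at $z$ with the same $i$ and the same level. Suppose $k_i=0$. As functions of the point, $F_{i,\zeta}=GF_{i,z}$, where $G$ is a constant times a ratio of two monomials whose gaps on the ball are $O(1)$. So $|G|\approx1$, and $dG$ is a bounded combination of the $\ell_{i,0,s}$ at $z$.

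Hence, where $|F_{i,\zeta}|\le2\eta$, we have $|F_{i,z}|\lesssim\eta$, and $dF_{i,\zeta}/\eta$ is a bounded combination of $dF_{i,z}/\eta$ and the $\ell_{i,0,s}$. Expand the determinant by multilinearity.
\end{proof}

\begin{theorem}\label{thm:chain}
There is $\mu=L^{-O(1)}$ with the following property. For each well-conditioned root $\zeta$, represented with $|\Im\zeta|\le1$, there is a chain $0=k^0,k^1,\dots,k^p$ in $\{0,\dots,K\}^n$ such that
\begin{enumerate}
\item $k^{j+1}-k^j\in\{0,1\}^n\setminus\{0\}$ for all $j<p$;
\item $\mathcal W_{k^j}(\zeta,\rho_0,2)\ge\mu$ for all $j$;
\item $\|\zeta\|_{\zeta,k^p}\le2^{-L}$.
\end{enumerate}
\end{theorem}

Applying Theorem \ref{thm:exchange} repeatedly to sets of positive volume could lose a factor $\poly$ at each of the $O(L)$ steps. We avoid this by following a single point, whose values are drawn from short random lists fixed in advance. The randomness is used only in the proof.

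\begin{proof}
All norms and frames are taken at $\zeta$. The \emph{labels} of the index $i$ are the forms $\ell_{i,l,s}$, of level $l$, and the Taylor polynomial of $F_{i,\zeta}/\eta$ of degree $m$, to which we give level $-1$. A \emph{state} $\sigma$ is a choice of one label for each $i$. It defines a polynomial map $\Phi^\sigma$, a vector of levels $k$, the vector $k^+=\max(k,0)$, and a ball $B^\sigma=B_{k^+}(\zeta,\rho_0)$. There are $O(K^n)$ states. Call $\sigma$ \emph{light} if $\vol(\DD^n\cap\Phi^\sigma(B^\sigma))<2\mu$.

Let $r=c/K$. For a state with all levels below $K$, put $\lambda_{i,s}=\ell_{i,k_i+1,s}/r$. The corresponding body $B$ lies between the open ball of radius $r$ and the ball of radius $2r/c_0$ for $\|\cdot\|_{\zeta,k^+}$. Cover $B^\sigma$ by $O(r^{-2n})$ translates $v_*+\frac12B$ with $v_*\in B^\sigma$. Apply Theorem \ref{thm:exchange} to each map $\Phi^\sigma(v_*+\cdot)$, and let $E^\sigma$ be the union of the exceptional sets. Then $\vol E^\sigma\le2^{-m}\poly$.

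To each label attach a list of $R$ independent uniform points of the unit disc. A \emph{sample} for a state is a choice of one point from each of its $n$ lists. We try to construct a sequence of pairs $(\sigma,v)$ such that $v\in B^\sigma$ and $\Phi^\sigma(v)$ is a sample.

Start with all levels equal to $-1$, and let $w$ consist of the first points of these lists. The map $(F_{i,\zeta})_i$ vanishes at $0$ and has Jacobian determinant at least $2^{-O(L)}$ in modulus. By (F5) and the choice of $\eta$, there is $v$ with $\Phi^\sigma(v)=w$ and $\|v\|_{\zeta,0}\le r$.

Suppose that $(\sigma,v)$ has been constructed, that all its levels are below $K$, and that $w=\Phi^\sigma(v)\notin E^\sigma$. Choose $v_*$ with $v\in v_*+\frac12B$. Theorem \ref{thm:exchange} gives $J\neq\emptyset$ and indices $s_j$ such that
\[
Y=\big\{(\ell_{j,k_j+1,s_j}(v'))_{j\in J}\ :\ v'\in v_*+B,\ \Phi^\sigma_i(v')=w_i\text{ for }i\notin J\big\}\subset\DD^J
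\]
has volume $\gtrsim r^{2n}m^{-3n}$. The construction has not yet looked at the lists of the labels $\ell_{j,k_j+1,s_j}$, $j\in J$. These lists form $R$ independent uniform points of $\DD^J$. So one of these points lies in $Y$, except with conditional probability at most $(1-cr^{2n}m^{-3n})^R$. In that case we switch to these labels for $j\in J$ and move to a corresponding $v'$.

Each step raises at least one level, so there are at most $n(K+1)$ steps. Each step has length $O(r)$ in the current norm, and the norms decrease. For small $c$, the point therefore always lies in the current ball $B^\sigma$. Choose $R=\poly$ so that the probability of ever missing $Y$ is at most $1/4$.

There are $O(K^nR^n)$ pairs of a state and a sample, and each sample is uniform in $\DD^n$. Choose $\mu=L^{-O(1)}$ small enough. Then, with probability at least $3/4$, no sample of any state lies in $E^\sigma$, and no sample of a light state lies in $\Phi^\sigma(B^\sigma)$. So with positive probability the construction continues until some level equals $K$, and it visits no light state. Take the vectors $k^+$ along such a run, without repetitions. Property 1 is clear, and property 2 follows from (F4) and \eqref{eq:approx}.

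In the last state, some component of $\Phi^\sigma$ is a linear form of level $K$. Since the state is not light, this form reaches modulus $\gtrsim\sqrt\mu\ge2^{-L}$ on $B^\sigma$. By \eqref{eq:euclid}, its modulus there is at most $2^{L+C}2^{-K}2^{\min k^p}/\gamma$. Thus $\min k^p\ge K-(C_1+3)L$. As $|\zeta|\le1/\gamma$, property 3 follows from \eqref{eq:euclid} when $C_3$ is large.
\end{proof}

\section{Algorithm}\label{sec:alg}
We first preprocess each $f_i$ as in Proposition \ref{prop:data}, with $C_*$ large in terms of $C_1,\dots,C_4$. For a rational point $z$ with $|\Re z|\le2^K/\gamma$, we can then compute all frames in time $\poly$. We can also compute the maps $\tilde\Phi$ of \eqref{eq:approx} in time $\poly$: the discrete Cauchy formula gives the Taylor coefficients of $F_{i,z}$ from $O(m^n)$ values on a polycircle in frame coordinates.

Put $\Sigma k=k_1+\cdots+k_n$ and
\[
\tilde B_k(z)=\{v:|\ell_{i,k_i,s}(v)|\le4\rho_0\text{ for all }i,s\},
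\]
so that $B_k(z,4\rho_0)\subset\tilde B_k(z)\subset B_k(z,c_0/8)$.

\begin{definition}
Let $\sigma_0=L^{-C}$ with $C$ large. The pair $(z,k)$ \emph{passes the test} if the following hold.
\begin{enumerate}
\item[(T1)] $|\Re z|\le2^{\min k}/\gamma$.
\item[(T2)] The estimate (F1) for the number of points of $\Z^n$ in $B_k(z,1)$ is at most $CL^n2^{\Sigma k}$.
\item[(T3)] For some chart $\Phi$, the set $\tilde\Phi(\tilde B_k(z))\cap(H+1)\DD^n$ contains a ball of radius $\sigma_0$.
\end{enumerate}
\end{definition}
By (F1) and (F2), the test takes time $\poly$. In Algorithm \ref{alg:main}, $\epsilon$ is a small constant and $W_{z,k}$ is a frame for $\|\cdot\|_{z,k}$. Grid points are dyadic with $O(L)$ bits, which \eqref{eq:euclid} allows.

\begin{algorithm}
\small
\caption{Computes the well-conditioned roots of $f$}\label{alg:main}
\begin{algorithmic}[1]
\STATE Preprocess $f_1,\dots,f_n$
\FOR{$k\in\{0,\dots,K\}^n$, in decreasing order of $\Sigma k$}
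\STATE $\mathcal C\gets\{0\}$
\FOR{$k'\in\{0,\dots,K\}^n$ with $k'-k\in\{0,1\}^n\setminus\{0\}$, and $z'\in Z_{k'}$}
\STATE Add to $\mathcal C$ a grid of $O(1)$ points covering $z'+B_{k'}(z',2\rho_0)$ with mesh $\epsilon\rho_0$
\ENDFOR
\STATE Remove from $\mathcal C$ the points $z$ for which $(z,k)$ fails the test
\STATE $Z_k\gets$ one point of $\mathcal C$ for each value of $\key(W_{z,k}/(\epsilon\rho_0),z)$
\ENDFOR
\FOR{$z\in Z_0$}
\STATE $\tilde F\gets\eta\tilde\Phi$, for the chart $\Phi=(F_{i,z}/\eta)_i$
\STATE Record $z+v$, to $m$ bits, for each $v\in\tilde B_0(z)$ with $\tilde F(v)=0$, $|\det d\tilde F(v)|\ge2^{-CL}$ \label{line:solve}
\ENDFOR
\STATE \textbf{return} the recorded points, with duplicates removed
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:det}
Let $f$ be any system of size at most $L$. Algorithm \ref{alg:main} uses $(N+\delta)\poly$ bit operations. Its output approximates, to $L$ bits, pairwise distinct simple roots of $f$ in $(\C^*)^n$. Every root with $\kappa(f,\zeta)\le2^L$ is among them.
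\end{theorem}

The proof rests on two lemmas. The first says that no root is lost, and the second that few points are kept.

\begin{lemma}\label{lem:complete}
Let $\zeta$ be well-conditioned. For each $k$ in its chain, $Z_k$ contains a point of $\zeta+B_k(\zeta,\rho_0)$, modulo $\ii\Z^n$.
\end{lemma}
\begin{proof}
We first check that $(z,k)$ passes the test whenever $\|z-\zeta\|_{\zeta,k}\le\rho_0$. Condition (T1) follows from $|\Re\zeta|\le1/(2\gamma)$ and \eqref{eq:euclid}.

For (T2), take $a_i,b_i$ from Lemma \ref{lem:root}. On $B_k(z,1)$ we have $|\pair{a_i-b_i,v}|\lesssim L2^{k_i}$. These $n$ forms map $\Z^n$ injectively into $\Z^n$, which gives the bound.

For (T3), Theorem \ref{thm:chain} and Lemma \ref{lem:transfer} give $\mathcal W_k(z,4\rho_0,H)\gtrsim\mu$. By \eqref{eq:approx} and (F4), the set in (T3) has volume $\gtrsim\mu m^{-n}$ for some chart. Now apply (F3).

We go down the chain by induction. At each $k$ there is a candidate within $O(\epsilon\rho_0)$ of $\zeta$ in the norm $\|\cdot\|_{\zeta,k}$. For $k=k^p$ it is $0$, by Theorem \ref{thm:chain}(3). For the other $k$ it belongs to the grid around the point found for the successor of $k$. This candidate passes the test. By Lemma \ref{lem:key}(1), its representative in $Z_k$ is within $\rho_0$ of $\zeta$ if $\epsilon$ is small.
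\end{proof}

\begin{lemma}\label{lem:count}
For every $k$ we have $|Z_k|\le(\delta+1)\poly$.
\end{lemma}
\begin{proof}
Let $u_{i,T}$ be the function of Lemma \ref{lem:smooth} for $f_i$. Put
\[
\hat\varphi_i(x)=\frac1p\log\sum_{a\in A_i}e^{p(h_{i,a}+\pair{a,x})},\qquad p=1+\log|A_i| .
\]
This function is smooth and convex, and $\varphi_i\le\hat\varphi_i\le\varphi_i+1$. For $z\in\T$ with real part $x$, define
\[
U_i(z)=\frac1{4\pi}\log\Big(|f_i(\ex z)|^2+\eta^2\ex(2\hat\varphi_i(x))\Big)+\sum_{l=0}^K\Big(u_{i,2^l}(x)+\sqrt{4^l+\gamma^2|x|_2^2}\Big).
\]
Every summand is smooth and plurisubharmonic. Up to a constant, $U_i$ is at most the support function of $(K+2)(P_i+[-\gamma,\gamma]^n)$. By Lemma \ref{lem:mass} and \eqref{eq:fat}, the measure $\nu=dd^cU_1\wedge\cdots\wedge dd^cU_n$ has total mass at most $(\delta+1)\poly$.

Let $(z,k)$ pass the test with the chart $\Phi$, and put $\Omega=\tilde B_k(z)\cap\{|\tilde\Phi|\le H+1\}$. We claim that on $z+\Omega$ the Levi form of $U_i$ satisfies
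\begin{equation}\label{eq:levi}
\partial\bar\partial U_i\gtrsim2^{k_i}|d\Phi_i|^2 .
\end{equation}
By (T1), real parts on $z+\Omega$ are $O(2^{k_i}/\gamma)$. So the square root with $l=k_i$ has Hessian $\gtrsim\gamma^22^{-k_i}$ times the identity. Together with Lemma \ref{lem:smooth}, this gives $\partial\bar\partial U_i\gtrsim2^{k_i}\|\cdot\|^2_{i,z,k_i}$. That proves \eqref{eq:levi} when $\Phi_i$ is linear.

Now let $k_i=0$ and $\Phi_i=F_{i,z}/\eta$. Up to a pluriharmonic function, the logarithm in $U_i$ equals $\log(|\Phi_i|^2+e^{2\Lambda})$, where
\[
\Lambda(v)=2\pi\big(\hat\varphi_i(x+\Re v)-h_{i,a_i}-\pair{a_i,x+\Re v}\big).
\]
By Lemma \ref{lem:norm}(2), the convex function $\Lambda$ is $O(1)$ for $\|v\|_{i,z,0}\le1/4$. Hence $|\partial\Lambda|\lesssim\|\cdot\|_{i,z,0}$ on $\Omega$. A direct computation gives
\[
\partial\bar\partial\log(|\Phi_i|^2+e^{2\Lambda})\ge\frac{e^{2\Lambda}}{(|\Phi_i|^2+e^{2\Lambda})^2}\,|d\Phi_i-2\Phi_i\,\partial\Lambda|^2 .
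\]
Since $|\Phi_i|\le H+2$ on $\Omega$, these bounds prove \eqref{eq:levi} in this case as well.

By (T3), (F4) and \eqref{eq:approx}, we have $\int_\Omega|\det d\Phi|^2\gtrsim\sigma_0^{2n}$. So \eqref{eq:levi} shows that the lift of $\nu$ to $\C^n$ has mass $\gtrsim2^{\Sigma k}\sigma_0^{2n}$ on $z+\Omega$. By (T2), the projection of $z+\Omega$ to $\T$ has fibres of size $\lesssim L^n2^{\Sigma k}$. The image of $z+B_k(z,1/8)$ in $\T$ therefore has $\nu$-mass $\gtrsim\sigma_0^{2n}L^{-n}$.

If several of these images share a point, then their norms are comparable and their centres are at bounded distance modulo $\ii\Z^n$. The points of $Z_k$ have distinct keys, so by Lemma \ref{lem:key}(2) each point of $\T$ lies in $O(1)$ of the images. Comparing with the total mass proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
The preprocessing costs $N\poly$. There are $(K+1)^n$ vectors $k$. By Lemma \ref{lem:count}, each has $(\delta+1)\poly$ candidates, and keys are compared by sorting. Line \ref{line:solve} takes time $\poly$ by (F2). This proves the bound on the cost.

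Let $\zeta$ be well-conditioned. By Lemma \ref{lem:complete}, $\zeta\in z+B_0(z,2\rho_0)$ for some $z\in Z_0$. The Jacobian determinant of $(F_{i,z})_i$ at $\zeta-z$ is at least $2^{-O(L)}$ in modulus. By \eqref{eq:approx} and (F5), line \ref{line:solve} records a point within $2^{O(L)-m}$ of $\zeta$, provided its constant $C$ is large.

Conversely, (F5) shows that each recorded point is within $2^{O(L)-m}$ of a simple root of $f$, and that distinct roots obtained in this way are at least $2^{-O(L)}$ apart. None of these implied constants depends on $C_4$. For large $C_4$, we can thus remove duplicates by sorting the points into the cells of a grid of intermediate mesh and comparing neighbouring cells.
\end{proof}

We now remove the dependence on the condition number.

\begin{theorem}\label{thm:stable}
Let $f$ be any system of size at most $L$. A randomized algorithm using $(N+\delta)\poly$ bit operations returns a system $f'$ with the same supports and with $|c'_{i,a}-c_{i,a}|\le2^{-L}|c_{i,a}|$, together with approximations to $L$ bits of pairwise distinct simple roots of $f'$ in $(\C^*)^n$. With probability at least $1-2^{-L}$, the number of these roots is $\delta$.
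\end{theorem}
\begin{proof}
Let $f''$ have coefficients $c_{i,a}(1+\xi_{i,a})$, where the $\xi_{i,a}$ are independent and uniform in the square of side $2^{-L-1}$ centred at $0\in\C$. By Bernstein's theorem, $f''$ almost surely has $\delta$ simple roots in $\T$. We show that, with the stated probability, all of them have $\kappa\le2^{O(L)}$.

Fix $b\in A_1\times\cdots\times A_n$, and let $\T_b$ be the set of $z\in\T$ such that each $b_i$ has gap $0$ at $\Re z$. Condition on all the $\xi_{i,a}$ other than $\xi_b=(\xi_{i,b_i})_i$. Then
\[
f''_i(\ex z)=c_{i,b_i}t^{b_i}\big(\xi_{i,b_i}-G_i(z)\big),
\]
where $G$ does not depend on $\xi_b$. On $\T_b$, multilinearity gives
\[
|\det dG|\le2^{O(L)}\sum_{a:\ \det(a_i-b_i)\ne0}\ \prod_i\ex(-g_{i,a_i}(\Re z)).
\]
In each summand, the gaps are nonnegative affine functions on $\T_b$ whose linear parts are independent integer vectors. So $\int_{\T_b}|\det dG|\le2^{O(L)}$.

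By (F4), the image under $G$ of $\{z\in\T_b:|\det dG(z)|\le\tau\}$ has volume at most $\tau2^{O(L)}$. The probability that $\xi_b$ lies in this image is also at most $\tau2^{O(L)}$. Sum over the $2^{O(L)}$ choices of $b$ and take $\tau=2^{-CL}$. With probability at least $1-2^{-L}$, every root in any $\T_b$ has $|\det dG|>\tau$, and hence $\kappa\le2^{O(L)}$.

The algorithm draws only the first $O(L)$ bits of each $\xi_{i,a}$. This defines $f'$, of size $O(L)$. If enough bits are drawn, (F5) shows that on the event above $f'$ also has $\delta$ distinct roots with $\kappa\le2^{O(L)}$. Apply Theorem \ref{thm:det} to $f'$, with $L$ replaced by $O(L)$.
\end{proof}

The output also describes the solutions of $f$ itself on the toric variety $X$. Suppose that $\delta>0$. Each $f_i$ is a section of the basepoint free line bundle of $P_i$ on $X$, and the residual $\max_i|f_i(t)|/\|f_i\|_t$ extends continuously to $X$. Let $V_X(f)$ be the zero scheme of these sections. It is the scheme defined by the homogenized equations in the Cox ring \cite{Tel20}.

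\begin{corollary}\label{cor:boundary}
Suppose that the algorithm of Theorem \ref{thm:stable} finds $\delta$ roots of $f'$. Let $\Omega\subset X$ be an open set, in the classical topology, such that $V_X(f)\cap\Omega$ is finite and the residual of $f$ exceeds $2^{-L}$ on $\partial\Omega$. Then the number of these roots in $\Omega$ is the sum of the multiplicities of the points of $V_X(f)\cap\Omega$.
\end{corollary}
\begin{proof}
Since $f'$ has $\delta$ isolated roots in the torus, it has no zero on the boundary of $X$, by Bernstein's second theorem \cite{Ber75}. No system on the segment from $f$ to $f'$ vanishes at a point of $\partial\Omega$. So the Euler number of the section over $\Omega$ is the same for $f$ and $f'$. As $X$ is Cohen--Macaulay, in both cases it is the length of the zero scheme in $\Omega$.
\end{proof}

\begin{remark}
If the $f_i$ have far fewer terms than their polytopes have lattice points, one can skip the preprocessing and answer the queries of Proposition \ref{prop:data} by scanning the terms. Theorems \ref{thm:det} and \ref{thm:stable} then hold with cost $(\delta+1)\sum_i|A_i|\cdot\poly$.
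\end{remark}

\section{Examples}\label{sec:examples}
The examples illustrate the bounds. We have not implemented the algorithm.

\begin{example}[Unmixed systems]
If all $P_i$ are equal to a full-dimensional polytope $P$, then $\delta=n!\vol P$ and $N\lesssim\delta$, so the cost is $\delta\poly$. In particular, a dense system of degree $d$ is solved with backward error $2^{-L}$ in $d^n\poly$ bit operations.
\end{example}

\begin{example}[A large Minkowski sum]
Take $P_1=[0,1]^3$, $P_2=[0,d]^2\times[0,1]$ and $P_3=[0,1]^2\times[0,d]$. The mixed volume is the permanent of the matrix of side lengths, so $\delta=2d^2+2d+2$. Also $N=O(d^2)$, and our cost is $d^2\poly$. The Minkowski sum has $(d+3)^3$ lattice points. Merely listing the row indices of the resultant matrix of \cite{Tel20} thus takes order $d^3$ operations.
\end{example}

\begin{example}[Solutions on the boundary]
The running example of \cite{Tel20} is
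\[
f_1=1+t_1+t_2+t_1t_2+t_1^2t_2+t_1^3t_2,\qquad f_2=1+t_2+t_1t_2+t_1^2t_2 .
\]
It has three simple solutions on a Hirzebruch surface, and only $(-1,-1)$ lies in the torus. Theorem \ref{thm:det} returns this point. Theorem \ref{thm:stable} returns three points with high probability. By Corollary \ref{cor:boundary}, for large $L$ one of them is close to each solution.
\end{example}

\section{Conclusion}
In any fixed dimension, a square Laurent polynomial system can be solved with coefficientwise backward stability in time softly linear in $N+\delta$. For systems that fill their Newton polytopes, this matches the combined length of input and output up to a factor $\poly$. No regularity, genericity or conditioning assumption is needed.

The exponent of $L$ depends on $n$, and we have not tried to make it small, so we make no claim about practical speed. Two questions remain open: whether the cost can be made softly linear in $L$ as well, as it is for $n=1$ \cite{IM23}, and whether the perturbation in Theorem \ref{thm:stable} can be chosen deterministically within the same bound.

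\end{document}
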